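\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\epsilon}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\one}{\mathbf 1}
\newcommand{\isom}{\xrightarrow{\;\sim\;}}
\def\Hom{{\rm Hom}}
\def\End{{\rm End}}
\def\Sym{{\rm Sym}}
\def\sgn{{\rm sgn}}
\def\std{{\rm std}}

\begin{document}

\title{Admissible representations of Neretin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
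\maketitle

\begin{abstract}
Let $\mc N_{d,r}$ be the Neretin group of almost automorphisms of a forest of $r$ rooted
$d$-ary trees. We classify its irreducible admissible complex representations, for all $d$ and
$r$, and we determine which of them are unitary.

For even $d$ they are the irreducible quotients of the exterior powers of the principal series.
For odd $d$ there is exactly one more family. It is parametrized by semisimple nondegenerate
bilinear forms on $\C^{d+1}$, together with irreducible representations of their stabilizers.

The proof uses restriction to finite Weyl groups and parabolic induction in their integral
representation rings, in the spirit of Solleveld's work on the K-theory of affine Hecke algebras.
It is essential to work over $\Z$: the rational version of the main step is false.
\end{abstract}

\tableofcontents

\section*{Introduction}

The Neretin groups were introduced in \cite{Ner1} as non-archimedean counterparts of the
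diffeomorphism group of the circle, with a view to their representations. Since then they have
become basic examples of totally disconnected locally compact groups. They are compactly generated
and simple \cite{Kap}, and they provided the first such groups without lattices \cite{BCGM}.

A smooth representation of a totally disconnected group is admissible if the vectors fixed by any
compact open subgroup form a space of finite dimension. For reductive $p$-adic groups \cite{Ber} and
for the automorphism group of a regular tree \cite{Ols}, every irreducible unitary representation
is admissible. Neretin groups behave differently. Caprace, Le Boudec and Matte Bon \cite{CLM} proved
that they are not of type I, see also \cite{Ari}, and Morando \cite{Mor} showed that their regular
representation is factorial. Thus one can construct unitary representations \cite{Ner1,Ner2}, but
one cannot hope to list all the irreducible ones. There remains the problem of finding the admissible dual.
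As far as we know it had not been determined for any Neretin group. We solve this problem for all of them.

Let $G = \mc N_{d,r}$. It acts on the boundary $X$ of a forest. Every partition $P$ of $X$ into $n$
balls yields a compact open subgroup $K_P$, which is normalized by a copy of the symmetric group $S_n$.
Hence an admissible representation $\pi$ restricts to a sequence of finite dimensional
$S_n$-representations $M_n = \pi^{K_P}$. We call the partitions $\lambda$ that occur in
the $M_n$ the \emph{shapes} of $\pi$.

Our starting point comes from \cite{Sol}. There Solleveld analyses modules of Hecke algebras by
restricting them to finite Weyl groups, in a way that is compatible with parabolic induction. He does
this in the lattices $R_\Z (W)$, instead of $\Q \otimes R_\Z (W)$, and that gives him access to the
torsion in K-theory. We apply the same strategy to the Weyl groups $S_n$ in $G$. Parabolic
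induction turns $\Lambda = \bigoplus_n R_\Z (S_n)$ into a ring, and the multiplicities in the $M_n$
define an additive map $m : \Lambda \to \Z$. This is the pairing of $\pi$ with classes in $K_0$
of the Hecke algebra of $G$ that come from compact open subgroups. The self-similarity of $X$ imposes the relation
\begin{equation}\label{eq:intro}\tag{$*$}
m (f [h_d] \, g) = m (f g) \qquad f,g \in \Lambda ,
\end{equation}
where $f[h_d]$ is a plethysm. Over $\Q$ the relation \eqref{eq:intro} excludes nothing, for it has a
solution which is positive on every partition of a relevant size (Example \ref{ex:planch}).
Over $\Z$ it turns out to be very restrictive.

\begin{thmintro}\label{thm:1} \textup{[see Theorem \ref{thm:shapes}]} \\
Let $\lambda$ be a shape of an admissible representation of $\mc N_{d,r}$. Then $\lambda$ is a
hook, or $d$ is odd and $\lambda$ has at most $d+1$ columns.
\end{thmintro}

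Both possibilities are realized. For $z \in \C^\times$ let $I_z$ be the principal series
representation. It is spanned by symbols $\ep_B$, one for each ball $B \subset X$, and $\ep_B$ equals
$z$ times the sum of the symbols of the $d$ children of $B$. For $k \geq 1$ the exterior power
$\ext^k I_z$ is admissible and has a unique irreducible quotient $\pi (k,z)$. Its shapes are hooks.

Suppose now that $d$ is odd. Put $E = \C^{d+1}$ and let $Y$ be the variety of linear bijections
$y : E \to \ext^d E$. After the choice of a volume form, these are the nondegenerate bilinear forms on $E$.
The group $H = GL(E)$ acts on $Y$, and every stabilizer $H_y$ contains the group $\mu_{d-1}$ of
scalars $\zeta$ with $\zeta^{d-1} = 1$. To an irreducible algebraic representation $\rho$ of $H_y$, on
which $\zeta \in \mu_{d-1}$ acts as $\zeta^r$, we attach a $G$-representation $\pi (y,\rho)$ with
\[
M_n = \Hom_{H_y} (\rho, E^{\otimes n}) \otimes \sgn .
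\]

\begin{thmintro}\label{thm:2} \textup{[see Theorem \ref{thm:main}]} \\
The following is a list, without repetitions, of all irreducible admissible representations
of $\mc N_{d,r}$.
\enuma{
\item The $\pi (k,z)$ with $k \in \Z_{\geq 1}$ and $z \in \C^\times$.
\item Only if $d$ is odd: the $\pi (y,\rho)$, where $(y,\rho)$ runs through the $H$-conjugacy
classes of pairs as above for which the orbit of $y$ is closed.
}
\end{thmintro}

The closed orbits are parametrized by the eigenvalues of the cosquare $\beta^{-T} \beta$, where $\beta$
is the matrix of the bilinear form $y$. They form the variety $(\C^\times)^g / W(B_g)$, where $2g = d+1$.
Notice that $\dim M_n$ grows polynomially in (a) and exponentially in (b).

\begin{thmintro}\label{thm:3} \textup{[see Theorem \ref{thm:unitary}]} \\
The representation $\pi (k,z)$ is unitary if and only if $|z|^2 = 1/d$ or it is the trivial
representation $\pi (1,1/d)$. The representation $\pi (y,\rho)$ is unitary if and only if all
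eigenvalues of the cosquare of $y$ have absolute value $1$.
\end{thmintro}

In particular there is no admissible complementary series. We say nothing about
representations that are not admissible.

Let us indicate the origin of the other ingredients. The principal series is classical, and its exterior
powers are analogues of the representations of diffeomorphism groups on configuration spaces from
\cite{VGG}. Building representations as direct limits over forests is Jones' technique for Thompson
groups \cite{Jon}. The family (b) is a construction of that kind, with signs that make it smooth for
$\mc N_{d,r}$, and we have not seen it in the literature. Paragraph \ref{par:vacuum} is modelled on
Lieberman's theorem about the infinite symmetric group \cite{Lie}. The passage from the vanishing of one
Schur functor to super vector spaces is familiar from \cite{BeRe,Del}.

\section{Restriction to symmetric groups}

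\subsection{Forest modules} \

In this paragraph we translate smooth representations of $G$ into sequences of representations of
symmetric groups. All representations are on complex vector spaces.

Fix $d \geq 2$ and $r \geq 1$, and put $X = \{1,\ldots,r\} \times \{1,\ldots,d\}^{\mathbb N}$.
A \emph{ball} is the set of all sequences with a given nonempty prefix. It is the disjoint union of $d$
balls, its children. A \emph{homothety} between two balls is a bijection which maps balls onto balls.
The Neretin group $G = \mc N_{d,r}$ consists of the homeomorphisms of $X$ which restrict to
homotheties on the members of some partition of $X$ into balls.

Let $K_B$ be the group of homotheties of a ball $B$, and for a partition $P$ of $X$ into balls write
$K_P = \prod_{B \in P} K_B$. These compact open subgroups form a neighbourhood basis of $1 \in G$.
For a clopen set $U \subset X$, let $G_U$ be the subgroup of elements supported in $U$.
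Since $\mc N_{d,r} \cong \mc N_{d,r+d-1}$, we assume that $1 \leq r \leq d-1$. Then the cardinalities
of the partitions $P$ make up the set
\[
\D = \{ n \geq 1 : n \equiv r \bmod (d-1) \} .
\]
We often use the following property.
\begin{enumerate}
\item[(T)] Consider two $k$-tuples of pairwise disjoint balls, such that both or neither cover $X$.
Then some $g \in G$ maps the first tuple to the second by homotheties.
\end{enumerate}
Indeed, the complements are unions of numbers of balls which are congruent modulo $d-1$, and
after subdivision these numbers are equal.

A \emph{forest module} $M$ consists of the following data.
\begin{itemize}
\item A functor $A \mapsto M(A)$ from finite sets with $|A| \in \D$, and their bijections, to vector
spaces. The elements of $A$ are called slots.
\item For every set $Q$ with $d$ elements, isomorphisms
\[
M ( \{ i \} \sqcup A) \isom M (Q \sqcup A)^{S_Q} ,
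\]
natural in $Q$ and $A$. We say that the slot $i$ is \emph{split} into the children $Q$.
\end{itemize}
We require that splittings of two different slots commute. Write $M_n = M(\{1,\ldots,n\})$ for
$n \in \D$ and $M_n = 0$ for all other $n \geq 0$. A vector is \emph{symmetric} in a set of slots
if it is fixed by all permutations of that set.

\begin{prop}\label{prop:forest}
The assignment $M(P) = \pi^{K_P}$ gives an equivalence between smooth $G$-representations
and forest modules. In particular $\pi$ is admissible if and only if all $M_n$ have finite dimension.
\end{prop}
\begin{proof}
By (T) every bijection $P \to P'$ between partitions is realized by some $g \in G$ which acts by
homotheties. This $g$ is unique modulo $K_P$ and $g K_P g^{-1} = K_{P'}$. Hence
$P \mapsto \pi^{K_P}$ is a functor, and it extends to all sets with cardinality in $\D$.
If $P'$ arises from $P$ by replacing one ball by its set of children $Q$, then
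$K_P \cong K_{P'} \rtimes S_Q$. The inclusion $\pi^{K_P} \subset \pi^{K_{P'}}$ is the required splitting.

Conversely, let $M$ be a forest module. Any two sequences of splittings from $P$ to a refinement $P'$
differ by interchanges of commuting splittings. So we can form $\pi = \varinjlim_P M(P)$, and the
transition maps are injective. An element $g \in G$ acts via $M(P) \to M(gP)$, for $P$ sufficiently fine.
The group $K_P$ fixes $M(P)$, so $\pi$ is smooth. Let $P'$ arise from $P$ by splitting all balls.
Splitting several slots simultaneously identifies $M(P)$ with the $(S_d)^{|P|}$-invariants in $M(P')$.
Repeating this, we find $\pi^{K_P} = M(P)$. The two constructions are mutually inverse.
\end{proof}

\subsection{The multiplicity functional} \

Here we exploit that multiplicities are integers. From now on in this section, $\pi$ is an
admissible representation with forest module $M$.

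We identify $\Lambda = \bigoplus_{n \geq 0} R_\Z (S_n)$ with the ring of symmetric functions
\cite[Chapter I]{Mac}. The product is parabolic induction, the Schur functions $s_\lambda$ are the
irreducible representations, and $h_n = s_{(n)}$. We write $f \leq g$ if $g - f$ is a sum of Schur
functions. The plethysm $f \mapsto f[g]$ is a ring homomorphism, and $f[g] \geq 0$ if $f,g \geq 0$.
Define an additive map $m : \Lambda \to \Z$ by
\[
m (s_\lambda) = \text{the multiplicity of } s_\lambda \text{ in } M_{|\lambda|} .
\]
Then $m(f) \geq 0$ for $f \geq 0$, and $m(h_1^n) = \dim M_n$. Put $F_0 = h_1$ and
$F_{t+1} = h_d [F_t] = F_t [h_d]$. This $F_t$ is the permutation representation of $S_{d^t}$ on the
cosets of the $t$-fold iterated wreath product of $S_d$.

\begin{lem}\label{lem:relation}
For all $f,g \in \Lambda$ and $t \geq 0$ we have $m (f[F_t] \, g) = m (f g)$.
\end{lem}
\begin{proof}
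It suffices to treat $t = 1$, with $f$ and $g$ homogeneous of degrees $k \geq 1$ and $l$.
Splitting $k$ slots gives an $S_k \times S_l$-isomorphism
$M_{k+l} \cong (M_{dk+l})^{(S_d)^k}$. Since $f[h_d]$ is obtained by inflating $f$ to $S_d \wr S_k$
and inducing to $S_{dk}$, the lemma follows from Frobenius reciprocity.
\end{proof}

\begin{ex}\label{ex:planch}
Let $\gamma > 0$ satisfy $\gamma^{d-1} = d!$. The ring homomorphism $\Lambda \to \mathbb R$ which sends the
power sum $p_1$ to $\gamma$, and all other power sums to $0$, is invariant under $f \mapsto f[h_d]$.
Restrict it to the degrees in $\D$ and divide by $\gamma^r$. The result is a rational solution of
\eqref{eq:intro} which is positive on every $s_\lambda$ with $|\lambda| \in \D$.
\end{ex}

We call an element $f \geq 0$ of $\Lambda$ \emph{null} if $m (f g) = 0$ for all $g \in \Lambda$.
Equivalently, $m (f h_1^n) = 0$ for all $n \geq 0$. By the branching rule, $s_\lambda$ is null
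if and only if no shape of $\pi$ contains $\lambda$. In that case we also say that $\lambda$ is null.
By Lemma \ref{lem:relation}, $f$ is null if and only if $f[h_d]$ is null.

\begin{prop}\label{prop:absorb}
Let $c > \max (d, \dim M_r)$ be an integer. If $w \geq 0$ and $c \, w \leq F_t$ for some $t$,
then $w$ is null.
\end{prop}
\begin{proof}
Let $\mc W$ be the set of all $w \geq 0$ such that $c \, w \leq F_t$ for some $t$.

\emph{Step 1. If $w \in \mc W$, $g \geq 0$ and $m (w h_{d-1} g) > 0$, then $m(w' g) > 0$ for
some $w' \in \mc W$.}

Write $F_t = c \, w + u$ with $u \geq 0$. Let $s_\mu (1^c)$ be the dimension of the
$GL_c$-representation with highest weight $\mu$. The Cauchy formula gives, for every $e \geq 0$,
\begin{equation}\label{eq:cauchy}
h_e [F_t] = \sum\nolimits_{|\mu| \leq e} s_\mu (1^c) \; s_\mu [w] \; h_{e - |\mu|} [u] .
\end{equation}
For $1 \leq |\mu| \leq d < c$ we have $s_\mu (1^c) \geq c$. By \eqref{eq:cauchy} with $e = d$,
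\[
w' := \sum\nolimits_{1 \leq |\mu| \leq d} s_\mu [w] \; h_{d - |\mu|} [u]
\]
satisfies $c \, w' \leq F_{t+1}$. So $w' \in \mc W$. Since $w \, s_\mu [w] = (h_1 s_\mu)[w]$,
formula \eqref{eq:cauchy} with $e = d-1$ shows that $w \, h_{d-1}[F_t] \leq C w'$ for some integer $C$.
By Lemma \ref{lem:relation}
\[
0 < m (w h_{d-1} g) = m (w \, h_{d-1}[F_t] \, g) \leq C \, m (w' g) .
\]

\emph{Step 2. For $f \geq 0$ we have $m (f h_1^{d-1}) \leq m (f h_{d-1}^{d-1})$.}

By Lemma \ref{lem:relation}, $m (f h_1^{d-1}) = m (f h_d^{d-2} h_1)$. Both $(d^{d-2},1)$ and
$((d-1)^{d-1})$ are partitions of $(d-1)^2$, and the first dominates the second. By the monotonicity of
Kostka numbers \cite{LiVi}, $h_d^{d-2} h_1 \leq h_{d-1}^{d-1}$.

\emph{Step 3.} Suppose that some element of $\mc W$ is not null. Choose $w \in \mc W$ and $n \geq 0$
with $m (w h_1^n) > 0$, such that $n$ is minimal. If $n \geq d-1$, then Step 2, followed by $d-1$
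applications of Step 1, yields $w' \in \mc W$ with $m (w' h_1^{n-d+1}) > 0$. Therefore $n \leq d-2$.
As $m$ takes integer values,
\[
\dim M_{n+1} = m (F_t h_1^n) \geq c \, m (w h_1^n) \geq c .
\]
But $M_{n+1} = 0$ unless $n + 1 = r$, and $\dim M_r < c$. This is a contradiction.
\end{proof}

\subsection{The shapes that occur} \

We combine Proposition \ref{prop:absorb} with two computations in $F_t$, and deduce Theorem \ref{thm:1}.

An element $f \geq 0$ of $\Lambda$ is a sum of Schur functors, so it can be evaluated on a super vector
space $W$. Then $h_n (W) = \Sym^n W$ and $f[g](W) = f(g(W))$. By \cite{BeRe}
\[
s_\lambda (\C^{a|b}) \neq 0 \quad \Longleftrightarrow \quad \lambda_{a+1} \leq b .
\]
Moreover $s_\lambda (\C^{0|b})$ is the irreducible $GL_b$-representation whose highest weight is the
transpose of $\lambda$. We note that
\begin{equation}\label{eq:fixed}
\Sym^d \C^{1|1} \cong \C^{1|1}, \qquad \Sym^d \C^{0|d+1} \cong \C^{0|d+1} \text{ for odd } d .
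\end{equation}
If $s_\mu \leq s_\lambda [h_d]$, then $s_\mu (W)$ is a summand of $s_\lambda (\Sym^d W)$.
With \eqref{eq:fixed} we obtain:

\begin{lem}\label{lem:stable}
Let $s_\mu \leq s_\lambda [h_d]$. If $\lambda$ is not a hook, then neither is $\mu$.
If $d$ is odd and $\lambda_1 \geq d+2$, then $\mu_1 \geq d+2$.
\end{lem}

\begin{lem}\label{lem:null}
\enuma{
\item There exists $N \geq 4$ such that $(N-2,2)$ is null.
\item If $d$ is odd, there exists $L \geq 1$ such that $(d+2,(d+1)^{L-1})$ is null.
}
\end{lem}
\begin{proof}
By Proposition \ref{prop:absorb} it suffices to show that partitions of these forms have unbounded
multiplicities in the $F_t$.

(a) Let $t \geq 2$. The iterated wreath product has one orbit on $\{1,\ldots,d^t\}$ and $t$ orbits on
the subsets with two elements. Hence $(d^t - 2,2)$ has multiplicity $t-1$ in $F_t$.

(b) Let $W$ be $E = \C^{d+1}$, regarded as an odd space. As $SL(E)$-representation, $F_i (W)$ is $E$ for
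even $i$ and $E^*$ for odd $i$. Restriction from $S_n$ to $S_{n-1}$ is the derivation
$\partial / \partial p_1$ of $\Lambda$. By the chain rule
\[
\partial F_t / \partial p_1 = \prod\nolimits_{i=0}^{t-1} h_{d-1}[F_i] .
\]
Take $t = 2s$. Since $\ext^{d-1} E \cong \ext^2 E^*$, we get an isomorphism of $SL(E)$-representations
\[
(\partial F_t / \partial p_1)(W) \cong \End \big( (\ext^2 E)^{\otimes s} \big) .
\]
The square $(\ext^2 E)^{\otimes 2}$ is reducible, so the dimension of the $SL(E)$-invariants
tends to infinity with $s$. Write $d^t - 1 = (d+1) L$. That dimension is the multiplicity of the
rectangle $((d+1)^L)$ in $\partial F_t / \partial p_1$. So it is the sum of the multiplicities of
$((d+1)^L,1)$ and $(d+2,(d+1)^{L-1})$ in $F_t$. The first of these is at most one, because $F_t (W)$
is irreducible. Thus the second is unbounded.
\end{proof}

\begin{thm}\label{thm:shapes}
Let $\lambda$ be a shape of $\pi$. Then $\lambda$ is a hook, or $d$ is odd and $\lambda_1 \leq d+1$.
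\end{thm}
\begin{proof}
Suppose that $\lambda$ violates this. By Lemma \ref{lem:relation} there are shapes
$\lambda = \lambda^0, \lambda^1, \lambda^2, \ldots$ of $\pi$ with
$s_{\lambda^{t+1}} \leq s_{\lambda^t}[h_d]$. In particular $|\lambda^t| = d^t |\lambda|$ is unbounded.
By Lemma \ref{lem:stable} no $\lambda^t$ is a hook. By Lemma \ref{lem:null}.a every $\lambda^t$ has
fewer than $N$ columns.

Let $d$ be even. Since $s_{\lambda^{t+1}} (\C^{0|N}) \neq 0$, the functor $s_{\lambda^t}$ does not
vanish on $\Sym^d \C^{0|N}$. That space is purely even, of dimension $\binom{N}{d}$. So $\lambda^t$
has at most $\binom{N}{d}$ rows and $|\lambda^t|$ is bounded, a contradiction.

Let $d$ be odd. By Lemma \ref{lem:stable} every $\lambda^t$ has at least $d+2$ columns. By Lemma
\ref{lem:null}.b its $(d+1)$-th column has length less than $L$. Hence fewer than $NL$ boxes of
$\lambda^t$ lie outside the first $d$ columns. Grade $W = \C^{0|d} \oplus \C^{0|N}$ by putting the summands in
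degrees $0$ and $1$. The highest weight vector of $s_{\lambda^{t+2}}(W)$ has degree less than $NL$.
On the other hand
\[
F_2 (\C^{0|d}) = \Sym^d \C^{0|1} = 0 ,
\]
so $F_2 (W)$ lives in degrees $\geq 1$ and $s_{\lambda^t}(F_2 (W))$ lives in degrees $\geq |\lambda^t|$.
The latter space contains $s_{\lambda^{t+2}}(W)$. Thus $|\lambda^t| < NL$ for all $t$, again a
contradiction.
\end{proof}

We call a smooth $G$-representation, or a forest module, \emph{narrow} if $d$ is odd and all
its shapes have at most $d+1$ columns.

\section{Irreducible representations}

\subsection{Exterior powers of the principal series} \

We construct the first family and show that its members are inequivalent.

For $z \in \C^\times$, let $I_z$ be the vector space with generators $\ep_B$, for all balls $B$,
and relations
\[
\ep_B = z \sum\nolimits_{B' \text{ child of } B} \ep_{B'} .
\]
The group $G$ acts by $g \ep_B = \ep_{gB}$ whenever $g|_B$ is a homothety. For instance
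$I_1 = C^\infty (X)$. Let $\C^A$ have the basis $\ep_i \; (i \in A)$, and write
$\one = \sum_i \ep_i$ and $\std_n = \C^n / \C \one$. The $S_d$-invariants in $\ext \C^d$ are spanned by
$1$ and $\one$. Hence $A \mapsto \ext^k \C^A$, with the splittings induced by
$\ep_i \mapsto z \sum_{j \in Q} \ep_j$, is a forest module. It corresponds to $\ext^k I_z$, which is
therefore admissible.

Let $\partial : \ext^k \C^A \to \ext^{k-1} \C^A$ be the contraction with the functional $\ep_i \mapsto 1$.
For $z = 1/d$ it commutes with splittings. For $z = 1$ the map $\one \wedge$ commutes with splittings.

\begin{prop}\label{prop:exterior}
Let $k \geq 1$. For $z \notin \{1,1/d\}$ the representation $\ext^k I_z$ is irreducible. Otherwise it has
exactly one proper nonzero subrepresentation, namely $\one \wedge \ext^{k-1} I_1$ for $z = 1$ and
$\ker \partial$ for $z = 1/d$.
\end{prop}
\begin{proof}
For $n > 2k$, the $S_n$-representation $\ext^k \C^n$ is the direct sum of the inequivalent irreducible
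representations
\[
A_n = \ker \partial \cong \ext^k \std_n \quad \text{and} \quad
C_n = \one \wedge \ext^{k-1} \C^n \cong \ext^{k-1} \std_n .
\]
Let $M'$ be a proper nonzero submodule. For all large $n \in \D$, the space $M'_n$ is $A_n$ or $C_n$.
We have $\dim (A_{n+d-1})^{S_d} = \dim A_n$, and likewise for $C_n$. Since $\dim A_n \neq \dim C_n$,
the same alternative holds for all large $n$.

Split the first slot in $(\ep_1 - \ep_2) \wedge (\ep_3 - \ep_4) \wedge \cdots \in A_n$ and apply
$\partial$. The result is $(dz - 1) (\ep_3 - \ep_4) \wedge \cdots$, so the first alternative forces $z = 1/d$.
Split the first slot in $\one \wedge \ep_2 \wedge \cdots \wedge \ep_k \in C_n$ and apply $\one \wedge$.
The result is
\[
(z - 1) \, \one \wedge \big( \sum\nolimits_{j \in Q} \ep_j \big) \wedge \ep_2 \wedge \cdots \wedge \ep_k ,
\]
so the second alternative forces $z = 1$.
\end{proof}

Let $\pi (k,z)$ be the unique irreducible quotient of $\ext^k I_z$. Via $\partial$,
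\begin{equation}\label{eq:special}
\pi (k,1/d) \cong \ker \partial \subset \ext^{k-1} I_{1/d} .
\end{equation}
In particular $\pi (1,1/d)$ is the trivial representation. The shapes of $\pi (k,z)$ have
at most $k+1$ rows, so it is not narrow.

Let $\pi$ be any admissible representation. Choose $j \geq 0$ disjoint balls $B^\circ_1, \ldots, B^\circ_j$
whose union has nonempty complement $U$, and put
\[
V_j (\pi) = \pi^{K_{B^\circ_1} \times \cdots \times K_{B^\circ_j} \times G_U} .
\]
This space has finite dimension. Let $B_1, \ldots, B_j$ be any other such balls, and let $g$ map each
$B_i^\circ$ homothetically onto $B_i$, as in (T). For $v \in V_j (\pi)$ the vector
\[
v (B_1, \ldots, B_j) := \pi (g) v
\]
does not depend on the choice of $g$. Permuting the arguments gives an action of $S_j$ on $V_j (\pi)$.
For $j \geq 1$ we define $\tau \in \End (V_j (\pi))$ by
\[
(\tau v)(B_1, \ldots, B_j) = \sum\nolimits_{B' \text{ child of } B_1} v (B', B_2, \ldots, B_j) .
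\]
This makes sense, because the right hand side is fixed by all the $K_{B_i}$ and by the elements supported
outside $B_1 \cup \cdots \cup B_j$.

\begin{lem}\label{lem:distinct}
The representations $\pi (k,z)$ are pairwise inequivalent.
\end{lem}
\begin{proof}
Only $(k,z) = (1,1/d)$ gives the trivial representation, so we exclude this pair. The image of
$\ep_{B^\circ_1} \wedge \cdots \wedge \ep_{B^\circ_k}$ is a nonzero element of $V_k (\pi (k,z))$, on which
$\tau$ acts as $z^{-1}$. Hence it suffices to show that $V_j (\pi (k,z))$ is zero for $j < k$ and
has dimension at most one for $j = k$.

Divide $U$ into $a \geq 2$ balls. The $S_a$-invariants in $\ext^k (\C^j \oplus \C^a)$ are
\[
\ext^k \C^j \; \oplus \; \one_a \wedge \ext^{k-1} \C^j .
\]
For $z \neq 1$, a vector with a nonzero second component is no longer symmetric in the balls of $U$ once
we split one of them. So $V_j (\ext^k I_z) = \ext^k \C^j$ for $z \neq 1$. This settles the case
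$z \notin \{1,1/d\}$. For $z = 1/d$, it combines with \eqref{eq:special} to give
$V_j = \ker \partial \cap \ext^{k-1} \C^j$, which is as required. For $z = 1$ the space $V_j$ lies in the
$S_a$-invariants of $\ext^k \std_{j+a} \cong \ext^k (\C^j \oplus \std_a)$, and these have dimension $\binom{j}{k}$.
\end{proof}

\subsection{Representations that are not narrow} \
\label{par:vacuum}

We show that the first family contains every irreducible admissible representation which is not narrow.
The first step is to find a vector which is fixed by a large subgroup.

\begin{lem}\label{lem:vacuum}
Let $\pi \neq 0$ be admissible and not narrow. There exists a ball $B$ such that $\pi^{G_B} \neq 0$.
\end{lem}
\begin{proof}
If $d$ is even, put $T = \emptyset$. If $d$ is odd, then by Lemmas \ref{lem:relation} and
\ref{lem:stable} $\pi$ has arbitrarily large shapes with at least $d+2$ columns, and we let $T$ be a set
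with $d+2$ elements. In both cases
\[
M'(A) := M (A \sqcup T)^{S_T}
\]
is nonzero for some nonempty $A$. By Theorem \ref{thm:shapes}, only hooks occur in the
$S_A$-representations $M'(A)$. All vectors below lie in these spaces, and we never split a slot of $T$.

The only hook in $h_2 [h_d] = \sum_j s_{(2d-2j,2j)}$ is $(2d)$. Consequently:
\begin{enumerate}
\item[(H)] if a vector is symmetric in two slots and we split both, then the result is symmetric
in the $2d$ new slots.
\end{enumerate}
For a slot $i$ we define an operator $a_i$ as follows. Split $i$, split one of its children, and
apply $1 - e_i$, where $e_i$ is the symmetrizer of the $2d-1$ resulting slots.

After one splitting we can find $u \neq 0$ which is symmetric in two slots $1,2$. We claim that
$a_2 a_1 u = 0$. Split both slots, and then one child of each. By two applications of (H) the result is
symmetric in the $2d$ grandchildren, and also in the remaining $2d-2$ children. Hence the shapes in the
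$S_{4d-2}$-representation which it generates have at most two rows. Being hooks, they occur in the
permutation representation $\C^{4d-2} = \C^{2d-1} \oplus \C^{2d-1}$. This is annihilated by
$(1 - e_1)(1 - e_2)$, which proves the claim. Taking $v = u$ or $v = a_1 u$, we obtain a vector $v \neq 0$
and a slot $i$ with $a_i v = 0$.

Next we prove the following by induction on $j$.
\begin{enumerate}
\item[($*_j$)] After any $j$ successive splittings of $i$ and its descendants, $v$ is symmetric in the
resulting slots. The outcomes of two such sequences correspond under every bijection between
these sets of slots.
\end{enumerate}
By naturality, $(*_j)$ implies that the outcomes of any two sequences of length $j+1$ correspond
under some bijection. So for $(*_{j+1})$ it suffices to check the symmetry for one sequence.
For length $1$ this is automatic, and for length $2$ it is the equation $a_i v = 0$. Let $j \geq 2$.
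After $j-1$ splittings $v$ is symmetric in at least two descendants of $i$. Split two of them, into $Q_1$
and $Q_2$, and let $R$ be the set of the others. The outcome is symmetric in $Q_1 \cup Q_2$ by (H),
and in $Q_1 \cup R$ by $(*_j)$. These sets overlap, so it is symmetric in their union.

Identify the slots of $v$ with a partition of $X$, and let $B$ correspond to $i$. Every $g \in G_B$ maps
some partition of $B$ homothetically to another one with the same cardinality. By $(*_j)$ it fixes $v$.
\end{proof}

We will use a theorem of Gottlieb \cite{Got} about inclusion matrices, in the following form.
\begin{enumerate}
\item[(G)] Let $j \leq d \leq n - j$, and let $f$ be a function from the $j$-element subsets of an
$n$-element set to a complex vector space. Suppose that for every $d$-element subset $Q$, the sum of $f$ over
the $j$-element subsets of $Q$ is zero. Then $f = 0$.
\end{enumerate}

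\begin{thm}\label{thm:wide}
Every irreducible admissible representation $\pi$ which is not narrow is equivalent to some $\pi (k,z)$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:vacuum} some $V_k (\pi)$ is nonzero. Take $k$ minimal and write $V = V_k (\pi)$.
If $k = 0$, then $\pi$ is trivial. So we assume that $k \geq 1$.

First we show that $S_k$ acts on $V$ by the sign character. Let $k \geq 2$ and let $v \in V$ be symmetric
in its first two arguments. Let $B, B_3, \ldots, B_k$ be disjoint balls that do not cover $X$, and let
$B'_1, \ldots, B'_d$ be the children of $B$. The vector
\begin{equation}\label{eq:pairs}
\sum\nolimits_{a < b} v (B'_a, B'_b, B_3, \ldots, B_k)
\end{equation}
is fixed by $K_B, K_{B_3}, \ldots, K_{B_k}$ and by all elements supported outside these $k-1$ balls.
By the minimality of $k$, it is zero. By (T), the sum \eqref{eq:pairs} then vanishes for all
disjoint balls $B'_1, \ldots, B'_d, B_3, \ldots, B_k$ that do not cover $X$. Apply (G), with $j = 2$, to a
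family of $d+2$ small disjoint balls. It gives $v = 0$. Hence a transposition acts on $V$ as $-1$.

Similarly $\tau$ is injective. Namely, if $\tau v = 0$, then by (T) the sum
$\sum_a v(B'_a, B_2, \ldots, B_k)$ vanishes for any $d$ disjoint balls $B'_a$ as above, and (G) with
$j = 1$ gives $v = 0$.

Thus there are $v \in V \setminus \{0\}$ and $z \in \C^\times$ with $\tau v = z^{-1} v$. The vectors
$v(B_1, \ldots, B_k)$ are alternating in the balls and they satisfy the defining relation of $I_z$
in the first argument. Hence they satisfy it in every argument, and
\[
\ep_{B_1} \wedge \cdots \wedge \ep_{B_k} \mapsto v (B_1, \ldots, B_k)
\]
defines compatible maps $\ext^k \C^P \to \pi$ for all partitions $P$ with more than $k$ balls.
Together they form a nonzero $G$-homomorphism $\ext^k I_z \to \pi$. So $\pi \cong \pi (k,z)$.
\end{proof}

\subsection{Narrow representations} \

In this paragraph $d$ is odd. We identify the category of narrow representations with a category
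of equivariant sheaves, and then we complete the classification.

Recall that $E = \C^{d+1}$ and $H = GL(E)$, and that $Y$ is the affine variety of bijections
$y : E \to \ext^d E$. The action is $h \cdot y = \ext^d (h) \, y \, h^{-1}$. Write $\ell = \ext^{d+1} E$.
Then $\ext^d E \cong \ell \otimes E^*$, and therefore
\begin{equation}\label{eq:double}
\ext^d (\ext^d E) \cong \ell^{d-1} \otimes E .
\end{equation}
Let $\mc E$ be the category of $H$-equivariant $\mc O (Y)$-modules $\M$ on which every
$\zeta \in \mu_{d-1}$ acts as $\zeta^{-r}$. The action of $H$ is required to be rational. The coordinates of $Y$
give an $H$-isomorphism $y : E \otimes \M \to \ext^d E \otimes \M$.

Let $W$ be $E$, regarded as an odd space. Since $d$ is odd, $\Sym^d W = \ext^d E$ is odd too, and $y$
preserves the parity. Hence
\[
\Phi (\M)(A) = (W^{\otimes A} \otimes \M)^H
\]
is a forest module, where a slot is split by applying $y$ to the corresponding tensor factor. Here $S_n$ acts
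on $W^{\otimes n}$ by the permutation action on $E^{\otimes n}$, twisted by the sign character.
So $\Phi (\M)$ is narrow.

\begin{prop}\label{prop:narrow}
The functor $\Phi$ is an equivalence from $\mc E$ to the category of narrow smooth $G$-representations.
\end{prop}
\begin{proof}
We construct an inverse $\Psi$. Let $M$ be a narrow forest module. For a polynomial
$H$-representation $U$ put
\[
\mc F (U) = \bigoplus\nolimits_n \Hom_H (E^{\otimes n}, U) \otimes_{\C [S_n]} (M_n \otimes \sgn) .
\]
By Schur--Weyl duality and narrowness, $\mc F (E^{\otimes n}) = M_n \otimes \sgn$. Splitting the first slot
gives isomorphisms
\[
\theta : \mc F (E \otimes U) \isom \mc F (\ext^d E \otimes U) .
\]
They are natural for permutations of $U = E^{\otimes n}$, so they are defined and natural for all polynomial $U$.
By means of the ordinary flip of tensor factors we can apply $\theta$ to any factor $E$.
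That agrees with the splitting of the corresponding slot, because moving one factor forwards past $i$ others and
$d$ factors backwards produces the sign $(-1)^{(d+1)i} = 1$. In particular the maps $\theta$ in two
different factors commute.

\emph{Step 1: periodicity.} We say that $U$ is divisible if $\ell^{-1} \otimes U$ is polynomial. Apply
$\theta$ to the first $d+1$ factors of $E^{\otimes (d+1)} \otimes U'$. This commutes with the permutations of
these factors, so we can restrict it to the alternating parts. With a fixed identification
$\ext^{d+1} (\ext^d E) \cong \ell^d$ we get natural isomorphisms
$\mc F (\ell \otimes U') \cong \mc F (\ell^d \otimes U')$. As tensoring with $\ell$ is fully faithful,
they amount to natural isomorphisms
\[
\delta : \mc F (U) \isom \mc F (\ell^{d-1} \otimes U) \qquad \text{for divisible } U .
\]
On $\mc F (E \otimes U)$ with $U$ divisible, $\delta$ commutes with $\theta$. Indeed, we can
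compute $\delta$ with slots of $U$.

\emph{Step 2: the module $\Psi (M)$.} For any finite dimensional rational $H$-representation $U$ we define,
by means of $\delta$,
\[
\tilde{\mc F}(U) = \varinjlim\nolimits_k \mc F (\ell^{k(d-1)} \otimes U) .
\]
This is a linear functor on a semisimple category. So $\tilde{\mc F}(U) = (U \otimes \M)^H$ for a
unique rational $H$-representation $\M$. It vanishes in degrees that are not congruent to $r$ modulo $d-1$, so
$\zeta \in \mu_{d-1}$ acts on $\M$ as $\zeta^{-r}$.

By Step 1, $\theta$ induces natural isomorphisms
$\tilde \theta : \tilde{\mc F}(E \otimes U) \to \tilde{\mc F}(\ext^d E \otimes U)$. They come from an
$H$-isomorphism $E \otimes \M \to \ext^d E \otimes \M$, that is, from a matrix with entries in $\End (\M)$.
The entries commute with each other, because the maps $\tilde \theta$ in two different factors commute.
The determinant is invertible, since it is the alternating part of the $(d+1)$-fold application of
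$\tilde \theta$. This makes $\M$ into an object $\Psi (M)$ of $\mc E$.

For $M = \Phi (\M)$, the map $\delta$ is multiplication by the unit $\det y \in \mc O (Y)$.
It follows that $\Psi \Phi (\M) \cong \M$, naturally.

\emph{Step 3: $M \cong \Phi \Psi (M)$.} For divisible $U$ the canonical map
$\kappa : \mc F (U) \to \tilde{\mc F}(U)$ is bijective. On $\mc F (E \otimes U)$ with $U$ divisible, it
intertwines $\theta$ and $\tilde \theta$.

Let $\sigma_i$ be the operation that splits the $i$-th factor $E$ of a tensor product, and then
all its children. It is an isomorphism, which replaces that factor by $\ext^d (\ext^d E)$. By \eqref{eq:double}
this is divisible. Let $\tilde \sigma_i$ be the same operation for $\tilde{\mc F}$, and put
\[
\iota_i = \tilde \sigma_i^{-1} \circ \kappa \circ \sigma_i .
\]
This is an isomorphism from $\mc F$ to $\tilde{\mc F}$, defined on all tensor products of polynomial
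representations with $i$-th factor $E$, and natural in the other factors. It has two properties.
\begin{itemize}
\item It intertwines $\theta$ and $\tilde \theta$ in any other factor, because $\sigma_i$, $\tilde \sigma_i$
and $\kappa$ do so.
\item If another factor is divisible, then $\iota_i = \kappa$, because in that case
$\kappa \sigma_i = \tilde \sigma_i \kappa$.
\end{itemize}
Hence on $\mc F (E^{\otimes n})$ we have
$\tilde \sigma_j \iota_i = \iota_i \sigma_j = \kappa \sigma_j$ for $j \neq i$, which means that
$\iota_i = \iota_j$. So for $n \geq 2$ we obtain an isomorphism $M_n \to \Phi \Psi (M)_n$ that does not depend
on $i$. It is $S_n$-equivariant and it commutes with the splitting of every slot. The partitions with at
least two balls are cofinal, so these maps form a natural isomorphism between the $G$-representations
associated with $M$ and $\Phi \Psi (M)$.
\end{proof}

Let $y \in Y$, and let $\rho$ be an irreducible algebraic representation of $H_y$ on which
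$\zeta \in \mu_{d-1}$ acts as $\zeta^r$. We define $\pi (y,\rho)$ by the forest module
\[
M(A) = \Hom_{H_y} (\rho, W^{\otimes A}) ,
\]
with splittings given by $y$. It is admissible. Now we allow any $d \geq 2$ again.

\begin{thm}\label{thm:main}
Every irreducible admissible representation of $\mc N_{d,r}$ appears exactly once among the following,
and all of these are irreducible and admissible.
\enuma{
\item The $\pi (k,z)$ with $k \geq 1$ and $z \in \C^\times$.
\item For odd $d$, the $\pi (y,\rho)$ with $H \cdot y$ closed in $Y$, where $(y,\rho)$ is taken up to
$H$-conjugacy.
}
\end{thm}
\begin{proof}
By Proposition \ref{prop:exterior}, Lemma \ref{lem:distinct} and Theorem \ref{thm:wide}, part (a) lists
the irreducible admissible representations that are not narrow. Narrowness passes to subrepresentations.
So by Proposition \ref{prop:narrow} the irreducible narrow representations correspond to the simple
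objects of $\mc E$.

A simple object $\M$ is finitely generated over $\mc O (Y)$. Its support is closed and $H$-stable, so it
contains a closed orbit $H \cdot y$, say with ideal $J$. By Nakayama's lemma $J \M \neq \M$, and hence
$J \M = 0$. Equivariant modules on $H \cdot y \cong H / H_y$ are equivalent to representations of $H_y$.
Thus the simple objects of $\mc E$ are classified by the pairs in (b), where $(y,\rho)$ corresponds to the
homogeneous vector bundle with fibre $\rho^*$. By Frobenius reciprocity $\Phi$ sends this bundle to
$\pi (y,\rho)$.
\end{proof}

Let us make the closed orbits explicit. Fix a volume form on $E$. Then $y \in Y$ becomes a nondegenerate
bilinear form, with matrix $\beta$, and $h \cdot \beta = \det (h) \, h^{-T} \beta h^{-1}$.
A scalar $\zeta$ acts as $\zeta^{d-1}$, so the $H$-orbits are the congruence classes of invertible matrices.
Two invertible complex matrices are congruent if and only if their cosquares $\beta^{-T} \beta$ are
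similar \cite[Lemma 2.1]{HoSe}.

Congruence classes are also the $H$-conjugacy classes in the nontrivial component of the extension
of $H$ by the inverse transpose. Such a class is closed if and only if it is semisimple
\cite[\S II.1]{Spa}, that is, if and only if the cosquare is diagonalizable.

The spectrum of a cosquare is stable under inversion. Its determinant is $1$ and $d+1 = 2g$ is even, so the
eigenvalues $\pm 1$ have even multiplicities. Therefore every closed orbit contains a matrix
\begin{equation}\label{eq:normal}
\beta_\nu = \bigoplus\nolimits_{i=1}^g \begin{pmatrix} 0 & 1 \\ \nu_i & 0 \end{pmatrix}
\qquad \nu \in (\C^\times)^g .
\end{equation}
The cosquare of $\beta_\nu$ has eigenvalues $\nu_i^{\pm 1}$, so the $\nu_i$ are unique up to
permutations and inversions.

\subsection{Unitarity} \

We determine which of the above representations admit a $G$-invariant inner product.
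In terms of forest modules, we need inner products on the $M(A)$ for which all bijections and all
splittings act isometrically.

\begin{thm}\label{thm:unitary}
\enuma{
\item $\pi (k,z)$ is unitary if and only if $|z|^2 = 1/d$ or $(k,z) = (1,1/d)$.
\item Let $d$ be odd and let $y$ correspond to $\beta_\nu$. Then $\pi (y,\rho)$ is unitary if and only if
$|\nu_i| = 1$ for all $i$.
}
\end{thm}
\begin{proof}
(a) If $|z|^2 = 1/d$, the splittings are isometric for the standard inner products on the $\ext^k \C^A$.
For the converse, note that the standard bilinear pairings identify the contragredient of $\ext^k I_z$ with
$\ext^k I_{1/(dz)}$. So for $z \notin \{1,1/d\}$ the Hermitian dual of $\pi (k,z)$ is
$\pi (k, 1/(d \bar z))$. By \eqref{eq:special}, $\pi (k,1)$ and $\pi (k+1,1/d)$ are Hermitian duals of each other.
A unitary representation is equivalent to its Hermitian dual, so Lemma \ref{lem:distinct} finishes the proof.

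(b) If all $|\nu_i| = 1$, then $\beta_\nu$ is a unitary matrix. Hence a scalar multiple of $y$, which lies in
the same orbit, is an isometry $E \to E^{\otimes d}$. Any inner product on $\rho$ then yields suitable inner products
on the spaces $M(A) \subset \rho^* \otimes W^{\otimes A}$.

Conversely, suppose that $\pi (y,\rho)$ is unitary. In the notation of the proof of Proposition \ref{prop:narrow},
$\mc F (U) = \Hom_{H_y}(\rho,U)$. Consider the two isomorphisms
\[
\sigma_1 ,\; \delta : \mc F (E \otimes \ell \otimes E^{\otimes n}) \to
\mc F (E \otimes \ell^d \otimes E^{\otimes n}) .
\]
Each is a composition of splittings with an identification of two irreducible $H$-subrepresentations
of a tensor power of $E$. Such an identification is a multiple of an isometry, and it is given by an element
of the group algebra of a symmetric group. As the symmetric groups act unitarily on $M$, we see that
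$\delta^{-1} \sigma_1$ is a scalar multiple of a unitary operator.

On the other hand, $\delta^{-1} \sigma_1$ is induced by the endomorphism $\det (y)^{-1} \ext^d (y) \, y$ of the
first factor $E$. This is a scalar multiple of the cosquare, or of its inverse, because
$\ext^d (\beta) = \det (\beta) \beta^{-T}$ under $\ext^d E \cong E^*$.

Let $E' \subset E$ be an eigenspace of the cosquare. It is $H_y$-stable. Every irreducible representation
of the reductive group $H_y$ occurs in a rational $H$-representation. Since $\ell^{d-1}$ is trivial on
$H_y$, it also occurs in $\ell \otimes E^{\otimes n}$ for some $n \geq 1$. So
$\Hom_{H_y}(\rho, E' \otimes \ell \otimes E^{\otimes n}) \neq 0$ for some $n \geq 1$, and this forces
$n + d + 2 \in \D$. As $y$ embeds $E$ in $E^{\otimes d}$, we may replace $n$ by $n + d - 1$. Hence one $n$
works for all eigenspaces $E'$.

It follows that all eigenvalues of the cosquare have the same absolute value.
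They are stable under inversion, so that value is $1$.
\end{proof}

\section{Examples}

We write out the classification for the almost automorphism groups of the two smallest regular trees.
Throughout, $P$ is a partition of $X$ into $n$ balls.

\subsection{The $3$-regular tree} \

Here $G \cong \mc N_{2,1}$. The admissible dual is $\Z_{\geq 1} \times \C^\times$, and
\[
\dim \pi (k,z)^{K_P} = \begin{cases}
\binom{n}{k} & z \neq 1, 1/2 ,\\[1mm]
\binom{n-1}{k} & z = 1 ,\\[1mm]
\binom{n-1}{k-1} & z = 1/2 .
\end{cases}
\]
The unitary part consists of the trivial representation and one circle for each $k$. Taking $n = 1$, we
see that the irreducible admissible representations with a nonzero $K_X$-fixed vector are the
$\pi (1,z)$ with $z \neq 1$.

\subsection{The $4$-regular tree} \

Here $G \cong \mc N_{3,2}$ and $n$ is even. Besides the $\pi (k,z)$ there is the family (b), with $E = \C^4$
and $\nu = (\nu_1,\nu_2)$. The condition on $\rho$ is that $-1 \in H_y$ acts trivially.

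If the four numbers $\nu_1^{\pm 1}, \nu_2^{\pm 1}$ are distinct, then $H_y$ is the diagonal torus of rank two in
$Sp_4 (\C)$. So $\rho$ is a character $(a,b) \in \Z^2$ with $a+b$ even, and
\[
\dim \pi (y,\rho)^{K_P} = \binom{n}{(n+a+b)/2} \binom{n}{(n+a-b)/2} .
\]
For $\nu = (-1,-1)$ the form is symplectic and $H_y = Sp_4 (\C)$. Thus every irreducible algebraic
representation of $Sp_4 (\C) / \{\pm 1\}$ gives an irreducible unitary admissible representation of $G$.
For trivial $\rho$, the spaces $M_2, M_4, M_6$ have the shapes
\[
(2), \qquad (4) + (2,2), \qquad (4,2) + (2,2,2) ,
\]
and dimensions $1, 3, 14$. In particular the second alternative in Theorem \ref{thm:1} does occur, and
the bound of $d+1$ columns is attained by a shape which is not a hook.

\end{document}
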